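\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\newcommand{\Real}{\mathbb{R}}
\newcommand{\Com}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Lin}{\mathcal{L}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\DK}{\mathsf{D}K}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Pin}{\Psi^{\mathrm{in}}}
\newcommand{\Pout}{\Psi^{\mathrm{out}}}
\newcommand{\av}[1]{\langle #1\rangle}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}

\begin{document}

\title{\textbf{The log-log blow-up law for the mass-critical
Schr\"odinger equation in all dimensions}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that, in every dimension, all solutions of the mass-critical
nonlinear Schr\"odinger equation with negative energy and mass slightly above
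that of the ground state blow up at the log-log rate.
Beyond dimension one, this was known only under the Spectral Property of Merle
and Rapha\"el, which has been checked numerically up to dimension ten.
We show that this property is false from dimension $27$ on.
By the method of multipliers, we replace it with a subordination inequality
which holds in all dimensions. No numerical input is used.
\end{abstract}

\section{Introduction}

Let $d\geq2$, $p:=1+4/d$ and $f(z):=|z|^{p-1}z$.
Given $u_0\in H^1(\Real^d)$, let $u\in C([0,T);H^1(\Real^d))$ be the maximal
solution of the \emph{mass-critical Schr\"odinger equation}
\begin{equation}\label{NLS}
 i\partial_tu+\Delta u+f(u)=0\,,\qquad u(0)=u_0\,.
\end{equation}
We write $\|\cdot\|$ for the norm of $L^2(\Real^d)$ and
$(\varphi,\psi):=\Re\int\varphi\overline\psi$.
The mass $\|u\|^2$, the momentum $(u,i\nabla u)$ and the energy
$$
 E(u):=\frac12\|\nabla u\|^2-\int F(u)\,,\qquad F(z):=\frac{|z|^{p+1}}{p+1}\,,
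$$
are conserved, and $\|\nabla u(t)\|\to\infty$ as $t\to T$ if $T<\infty$
(see~\cite{Caz}).
The \emph{ground state}~$Q$ is the positive radial $H^1$ solution of
$-\Delta Q+Q=Q^p$. Solutions with $\|u_0\|<\|Q\|$ are global.
Our main result describes the blow-up just above this threshold.

\begin{Theorem}\label{Thm.main}
Let $d\geq2$. There exists $\alpha>0$ such that, whenever
$\|u_0\|^2<\|Q\|^2+\alpha$ and $E(u_0)<0$, one has $T<\infty$ and
\begin{equation}\label{loglog}
 \lim_{t\to T}\ \frac{\|\nabla u(t)\|}{\|\nabla Q\|}
 \left(\frac{T-t}{\log|\log(T-t)|}\right)^{1/2}=\frac1{\sqrt{2\pi}}\,.
\end{equation}
\end{Theorem}

These data form a non-empty open subset of $H^1(\Real^d)$, and no symmetry is
assumed. The proof has five parts:
\begin{enumerate}
\setlength\itemsep{0em}
\item[(i)] Pointwise bounds for the ground state; \hfill Section~\ref{Sec.Q}.
\item[(ii)] Absence of non-zero eigenvalues of the linearisation; \hfill Section~\ref{Sec.evs}.
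\item[(iii)] Construction of a corrected virial multiplier; \hfill Section~\ref{Sec.mult}.
\item[(iv)] Construction of radiating profiles; \hfill Section~\ref{Sec.prof}.
\item[(v)] Integration of the virial identity; \hfill Section~\ref{Sec.dyn}.
\end{enumerate}

The law~\eqref{loglog} was predicted in~\cite{Fraiman,LPSS}.
Perelman~\cite{Perelman} constructed such solutions for $d=1$.
Merle and Rapha\"el \cite{MR1,MR2,MR3,MR4} proved the statement of
Theorem~\ref{Thm.main} for $d=1$, and in higher dimensions under the following
hypothesis. Put $r:=|y|$, $U:=Q^{p-1}$, $\Lambda:=\frac d2+y\cdot\nabla$ and,
for $\eps=\eps_1+i\eps_2$,
$$
 H[\eps]:=\int|\nabla\eps|^2+\frac12\int r\,\partial_rU\,(p\,\eps_1^2+\eps_2^2)\,.
$$
Their \emph{Spectral Property} requires $H$ to control
$\int|\nabla\eps|^2$ and a local $L^2$ norm of~$\eps$ whenever
$\eps_1\perp Q,\Lambda Q,y_jQ$ and $\eps_2\perp\Lambda Q,\Lambda^2Q,\partial_jQ$.
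Numerically assisted verifications were given by Fibich, Merle and
Rapha\"el~\cite{FMR} in low dimensions, and by Yang, Roudenko and
Zhao~\cite{YRZ} for $d\leq10$ and, for radial functions, $d\leq12$.
As far as we know, Theorem~\ref{Thm.main} was open for every $d\geq11$,
and the available proofs for $2\leq d\leq10$ depend on these computations.
The problem cannot be settled by verifying the hypothesis in the remaining
dimensions.

\begin{Theorem}\label{Thm.false}
If $d\geq27$, then $H$ is negative on a real function in $H^1(\Real^d)$ which
satisfies all the orthogonality conditions above.
In particular, the Spectral Property is false.
\end{Theorem}

Our way around this obstruction resembles the work of Fanelli,
Krej\v{c}i\v{r}\'ik and Vega~\cite{FKV} on non-self-adjoint Schr\"odinger
operators. They add further multipliers to the generator of dilations until the
unsigned terms are form-subordinated to the Laplacian with a bound less than one.
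They also exclude eigenvalues through a pointwise domination, which reduces the
question to an inequality at zero energy.
Their theorems need small potentials and do not apply here, but both ideas have analogues.
Indeed, the Spectral Property is a subordination condition for $r\partial_rU$,
and we restore it by adding finitely many multipliers.

The linearisation of~\eqref{NLS} at $e^{it}Q$ is $\partial_t\eps=-i\Lin\eps$, where
$$
 \Lin\eps:=L_+\eps_1+iL_-\eps_2\,,\qquad
 L_+:=-\Delta+1-pU\,,\qquad L_-:=-\Delta+1-U\,.
$$
Let $\X$ be the real Hilbert space of all $\eps\in H^1_\loc(\Real^d;\Com)$ with
$$
 \|\eps\|_\X^2:=\|\nabla\eps\|^2+\|\eps\|_\loc^2<\infty\,,\qquad
 \|\eps\|_\loc^2:=\int(1+r)^{-3}|\eps|^2\,.
$$
By the Hardy inequality (with a logarithm if $d=2$), the form
$\|\cdot\|_\loc^2$ is compact on~$\X$.
Let $\rho$ be the radial Schwartz solution of $L_+\rho=r^2Q$, and set
$$
 \mathcal N:=\mathrm{span}_\Real\{Q,\ y_jQ,\ r^2Q,\ i\Lambda Q,\ i\partial_jQ,\ i\rho\}\,,
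 \qquad
 \X_c:=\{\eps\in\X:\ (\eps,\varphi)=0\ \ \forall\varphi\in\mathcal N\}\,.
$$
By a \emph{corrector} we mean a finite sum
$K[\eps]=\sum_j(\eps,\varphi_j)(\eps,\psi_j)$ with
$\varphi_j,\psi_j\in C_0^\infty(\Real^d;\Com)$.
Its derivative along the linearised flow is
$$
 \DK[\eps]:=\sum_j\Big[(\eps,\Lin(i\varphi_j))\,(\eps,\psi_j)
 +(\eps,\varphi_j)\,(\eps,\Lin(i\psi_j))\Big]\,.
$$

\begin{Theorem}\label{Thm.sub}
Let $d\geq2$. For every $C_0>0$ there exists a corrector~$K$ such that
\begin{equation}\label{sub}
 \forall\eps\in\X_c\,,\qquad
 C_0\,\|\eps\|_\loc^2-\DK[\eps]\leq\frac12\int|\nabla\eps|^2\,.
\end{equation}
\end{Theorem}

In particular, $H+\DK$ is coercive on~$\X_c$ for a suitable~$K$.
The proofs draw on the following work.
\begin{itemize}
\item
Theorem~\ref{Thm.sub} is deduced from the absence of eigenvalues
(Proposition~\ref{Prop.evs}). Embedded eigenvalues were excluded by Collot,
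Germain and Pacherie~\cite{CGP} for $d=1$, by Li and Yang~\cite{LY} for the
cubic equation in~$\Real^3$, and, away from the thresholds, by Kim~\cite{Kim}
for pure powers in all dimensions. We need the spectral gap and the thresholds
too, so we give a complete proof. It uses the sign argument of~\cite{CGP} and a
radial version of the one-dimensional factorisations in~\cite{CGNT,Martel}.
\item
The passage from eigenvalues to multipliers is a duality argument, of the kind
used for Lyapunov inequalities in control theory, combined with an expansion in
generalised eigenfunctions.
\item
The plan of steps (iv) and (v) is due to Merle and Rapha\"el \cite{MR2,MR3,MR4}:
self-similar profiles, a local virial identity, and a Lyapunov functional built
from the outgoing mass. Since the corrector changes the decomposition of the
solution, we carry out these steps in full.
\end{itemize}

We use the following classical facts, valid in every dimension.
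The function~$Q$ is smooth, $Q'<0$ for $r>0$, and $Q'/Q\to-1$ as $r\to\infty$.
By \cite{Weinstein,Kwong,CGNT}, $L_-\geq0$, $L_+\geq0$ on functions with
vanishing spherical means, $\ker L_-=\mathrm{span}\{Q\}$,
$\ker L_+=\mathrm{span}\{\partial_jQ\}$, and
\begin{equation}\label{Weinstein}
 (\Lin\eps,\eps)>0\qquad\mbox{for all non-zero }\eps\in H^1\cap\X_c\,.
\end{equation}
Direct calculation gives $L_+\Lambda Q=-2Q$, $L_-(r^2Q)=-4\Lambda Q$ and
$L_-(yQ)=-2\nabla Q$. Hence $\varphi\mapsto\Lin(i\varphi)$ preserves~$\mathcal N$,
and $(Q,\rho)=\frac12\|rQ\|^2$.
Finally, the variational characterisation of~$Q$ implies (see~\cite{MR1}) that
for each $\delta>0$ there is $\alpha>0$ such that
\begin{equation}\label{close}
 E(v)<0\,,\ \ \|v\|^2<\|Q\|^2+\alpha
 \quad\Longrightarrow\quad
 \inf_{\lambda,x,\gamma}\big\|e^{-i\gamma}\lambda^{d/2}v(\lambda\,\cdot+x)-Q\big\|_{H^1}<\delta\,.
\end{equation}

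\section{The ground state: pointwise bounds}\label{Sec.Q}

In this section and the next, a dot denotes the derivative in $\tau:=\log r$. Set
$$
 \nu:=\frac{d-2}2\,,\qquad q:=r^\nu Q\,,\qquad \theta:=-\frac{\dot Q}{Q}>0\,,\qquad
 n:=\frac{2\,r^2U}{d+2}\,,\qquad Z:=\dot\theta-n\,.
$$
Then $\dot q=-(\theta-\nu)q$, and the equation for~$Q$ yields
\begin{equation}\label{ODE}
 Z=(\theta-\nu)^2-\nu^2+\frac d2\,n-r^2\,,\qquad
 \dot n=\Big(2-\frac{4\theta}d\Big)n\,,\qquad
 \dot Z=2(\theta-\nu)Z+2n-2r^2\,.
\end{equation}
We first dominate~$U$ by a potential whose zero-energy problem is explicitly
solvable.

\begin{Lemma}\label{Lem.Q}
One has $Z>0$, and there is $r_0\in(0,\sqrt d\,]$ such that
\begin{equation}\label{dom}
 r^2U\leq d(d+1)\,\frac{r_0^2\,r^2}{(r_0^2+r^2)^2}
 =\frac{d(d+1)}{4\cosh^2(\tau-\log r_0)}\,.
\end{equation}
\end{Lemma}
\begin{proof}
The function $q^2Z$ vanishes at $\tau=\pm\infty$. Its derivative is
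$2r^2q^2(\frac{2U}{d+2}-1)$, and $U$ is strictly decreasing. Hence $Z>0$.

Put $Y:=\dot\theta-2\theta+\frac2d\theta^2$ and $k:=\theta/r^2$. From~\eqref{ODE},
$$
 \frac{d}{d\tau}(q^2Y)=\frac4d\,\theta\,r^2q^2\,(k-1)\,,\qquad
 r^2\dot k=Y-\frac2d\,\theta^2\,.
$$
Again $q^2Y$ vanishes at $\tau=\pm\infty$. If it were not everywhere positive,
it would attain a non-positive minimum. There $k=1$ and $\dot k<0$, so its second
derivative would be negative, which is impossible.
Thus $Y>0$, and this forces $k_0:=\lim_{r\to0}k\geq1$.

The inequality $Y>0$ says that $r^2(1/\theta-1/d)$ is decreasing. Therefore
$\theta\geq dr^2/(r_0^2+r^2)$ with $r_0^2:=d/k_0\leq d$.
Integrating $\dot U=-\frac4d\theta U$ gives $U\leq U(0)(1+r^2/r_0^2)^{-2}$.
The equation at the origin gives $U(0)=1+dk_0=(r_0^2+d^2)/r_0^2$,
and~\eqref{dom} follows.
\end{proof}

The positivity of~$Z$ is enough to disprove the Spectral Property.

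\begin{proof}[Proof of Theorem~\ref{Thm.false}]
Let $a:=d/7$ and $\eps:=r^{a-2}y_1y_2\,Q$. The angular part of~$\eps$ is a
spherical harmonic of degree two, so the orthogonality conditions hold.
Let $\av{\cdot}$ be the average with respect to $r^{2a}q^2\,d\tau$ and
$z:=\theta-\nu-a$. Then $H[\eps]$ is a positive multiple of
$$
 I:=\av{z^2}+(\nu+2)^2-\frac{p(d+2)}d\av{\theta n}\,.
$$
Integration by parts gives $\av{\dot g}=2\av{zg}$.
The choices $g=1,z,n,Z$ yield, in this order,
$$
 \av z=0\,,\qquad 2\av{z^2}=\av{Z+n}\,,\qquad
 \frac{d+2}d\av{\theta n}=\frac{d+2a}2\av n\,,\qquad
 \av{r^2}=\av n+a\av Z\,.
$$
Averaging the first identity in~\eqref{ODE}, we get
$\frac{d-1}2\av n=\nu^2-a^2+(a+\frac12)\av Z$. Since $\av Z>0$,
\begin{align*}
 I&=(\nu+2)^2+\frac{\av Z}2-\frac{d+3+2pa}{2}\av n
 <(\nu+2)^2-\frac{d+3+2pa}{d-1}\,(\nu^2-a^2)\\
 &=-\frac{62\,d^2(d-24)-3920\,d+7056}{1372\,(d-1)}\,.
\end{align*}
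This is negative for $d\geq27$, because then $62\,d(d-24)\geq5022$.
\end{proof}

The next inequality will control the radial spectrum. Define
\begin{equation}\label{Vpm}
 \xi:=\theta-\frac{d-1}2\,,\qquad e:=\Big(\xi-\frac32\Big)^2,\qquad
 V_-:=e+Z+n\,,\qquad V_+:=e+5Z+\Big(3-\frac4d\Big)n\,.
\end{equation}

\begin{Lemma}\label{Lem.V}
For all $r>0$, one has $V_\pm>0$ and $V_+V_->r^4$.
\end{Lemma}
\begin{proof}
Positivity follows from $Z>0$. Let $c:=\sqrt{3-4/d}\geq1$ and
$J:=\sqrt{(e+Z)(e+5Z)}$. By the Schwarz inequality,
$\sqrt{V_+V_-}\geq J+cn$. In view of~\eqref{ODE}, it suffices to prove
\begin{equation}\label{goal}
 J>r^2-cn=\Big(\xi+\frac12\Big)^2-Z+\delta\,,\qquad
 \delta:=\Big(\frac d2-c\Big)n-\nu^2\,.
\end{equation}
We claim that $\delta\leq0$ unless $d=3$ and $r<2$, and that $\delta<1/100$ in
all cases. For $d=2$, $\delta=0$. In general \eqref{dom} gives
$n\leq d(d+1)/(2d+4)$, so $\delta\leq0$ as soon as
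$$
 c\geq\frac32+\frac{d-8}{2d(d+1)}\,.
$$
This holds for $d=4$ and $d=5$, where it reads $\sqrt2\geq1.4$ and
$\sqrt{2.2}\geq1.45$. It holds for $d\geq6$ because
$\sqrt{7/3}>\frac32+\frac1{64}$.
For $d=3$ we have $\delta\leq0.21\,n-0.25$, where $n\leq1.2$ everywhere and
$n\leq\frac{288}{245}<1.18$ for $r\geq2$ by~\eqref{dom}. The claim follows.

\paragraph{\fbox{Case $\xi\leq0$.}}
Here $J\geq e\geq(\xi+\frac12)^2+2$, which gives~\eqref{goal}.

\paragraph{\fbox{Case $0<\xi\leq Z$.}}
Here $J\geq\mu(\xi):=\sqrt{(e+\xi)(e+5\xi)}=\sqrt{(\xi^2+\frac14)^2+5}$,
while $r^2-cn\leq\xi^2+\frac14+\delta$. We check that
\begin{equation}\label{edge}
 \mu(\xi)>r^2-cn\,.
\end{equation}
This is clear if $\delta\leq0$. Otherwise $r^2<4$, so we may assume $\mu<4$,
and then $\mu-\xi^2-\frac14>\frac58>\delta$.

\paragraph{\fbox{Case $Z<\xi$.}}
Put $m(\xi):=\mu(\xi)/\xi$. From $m^2=\xi^2+\frac12+\frac{81}{16}\xi^{-2}$ we see
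that $m>\max\{\xi,1\}$ and $m'\leq1$. For fixed~$\xi$ the quotient $J/Z$ does not
increase with~$Z$, so $J\geq mZ$. It remains to show that $D:=mZ+cn-r^2$ is
positive. By~\eqref{ODE} and $\dot\xi=Z+n$,
$$
 \dot D=2(m+1)D+Z\big[m'Z-m-2m(m-\xi)\big]
 +n\Big[m'Z-2(c-1)m-\frac{4c\,\theta}d\Big]\,.
$$
The first bracket is negative. The second is at most $\xi\,[3-2c(1+2/d)]$.
This is non-positive, since $c\geq1$ for $d\leq4$, $c>1.4$ for $d=5$ and
$c>1.5$ for $d\geq6$. Hence $\dot D<2(m+1)D$ on the open set $\{Z<\xi\}$.

Suppose that $D\leq0$ at a point of this set. Then $D$ is negative on the
remainder of the same component. A finite right end point would have $Z=\xi$,
and so would contradict~\eqref{edge}. If there is none, then $-D$ grows at least
like~$r^4$, which contradicts $-D\leq r^2$.
\end{proof}

\section{Absence of eigenvalues: reduction to positive operators}\label{Sec.evs}

We work in~$\X$ rather than in $L^2$, so that threshold resonances are excluded
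together with eigenvalues.

\begin{Proposition}\label{Prop.evs}
Let $\omega\in\Real\setminus\{0\}$. If $v_1,v_2\in\X$ satisfy
$L_+v_1=\omega v_2$ and $L_-v_2=\omega v_1$ as distributions, then $v_1=v_2=0$.
\end{Proposition}
\begin{proof}
Suppose that a non-trivial solution exists; it is smooth. We may assume that
$\omega>0$ and that both functions are real radial multiples of one spherical
harmonic of degree~$\ell$. We keep the symbols~$v_j$ for the radial factors and
write $\tilde v:=r^{(d-1)/2}v$. Then
$$
 \Big(-\partial_r^2+\frac{(\nu+\ell)^2-\frac14}{r^2}+1\mp\omega\Big)
 (\tilde v_1\pm\tilde v_2)=U\,(p\,\tilde v_1\pm\tilde v_2)\,.
$$
Membership in~$\X$ determines the behaviour as $r\to\infty$.
For $\omega\neq1$ we apply Levinson's theorem on integrable perturbations of
systems with constant coefficients \cite[Ch.~3, Thm.~8.1]{CL}.
For $\omega=1$ we use that the right-hand side is exponentially small. We find:
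\begin{itemize}
\setlength\itemsep{0em}
\item if $\omega<1$, then $v_1$ and $v_2$ decay exponentially;
\item if $\omega=1$, then $v_1-v_2$ decays exponentially, and $v_1+v_2$ is a
multiple of $r^{-2\nu-\ell}$ up to an exponentially small term;
\item if $\omega>1$, then
$(\tilde v_1,\tilde v_2)=C e^{-\sqrt{1+\omega}\,r}\big((1,-1)+o(1)\big)$ with $C\neq0$.
\end{itemize}
These relations may be differentiated.

Next we produce a non-trivial solution $\Phi=(\Phi_1,\Phi_2)$ of
\begin{equation}\label{sys}
 -\ddot\Phi_1+W_+\Phi_1=\omega r^2\Phi_2\,,\qquad
 -\ddot\Phi_2+W_-\Phi_2=\omega r^2\Phi_1\,,
\end{equation}
where both operators $-\partial_\tau^2+W_\pm$ are non-negative and
$\Phi,\dot\Phi=O(r)$ as $r\to0$.
For $\ell\geq1$ we take $\Phi:=r^\nu(v_1,v_2)$,
$W_+:=(\nu+\ell)^2+r^2(1-pU)$ and $W_-:=(\nu+\ell)^2+r^2(1-U)$.

For $\ell=0$, let $L_\pm$ act on the functions~$\tilde v$, and put
$A:=\partial_r+\xi/r$ and $B:=\partial_r+(\xi-1)/r$.
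Their kernels are spanned by~$\tilde Q$ and $g:=r\tilde Q$, respectively.
With formal adjoints in $L^2(dr)$,
$$
 L_-=A^*A=-\partial_r^2+\frac{\xi^2+\xi-\dot\xi}{r^2}\,,\qquad
 L_+=L_--\Big(2+\frac4d\Big)\frac n{r^2}\,.
$$
Since $A^*g=-2\widetilde{\Lambda Q}$, the real symmetric fourth-order operator
$g\,AL_+A^*g$ annihilates constants. It therefore has the form
$\partial_r(\,\cdots)\partial_r$. In other words,
$$
 AL_+A^*=B^*M_+B
$$
for a Schr\"odinger operator~$M_+$. Put $M_-:=BB^*$.
The coefficient of $-\partial_r^2$ in any product
$(\partial_r+a)(-\partial_r^2+V)(-\partial_r+a)$ is $V+a^2+3a'$.
Comparing the cases $a=\xi/r$ and $a=(1-\xi)/r$ identifies~$M_+$, and we obtain
$$
 M_\pm=-\partial_r^2+\frac{V_\pm-\frac14}{r^2}
$$
with $V_\pm$ from~\eqref{Vpm}. The function
$\phi:=BA\tilde v_2=r\tilde Q\,\big((v_2/Q)'/r\big)'$ satisfies
$M_-M_+\phi=\omega^2\phi$. It is non-trivial, because $L_+L_-$ is nilpotent on
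the span of $Q$ and $r^2Q$. Hence $\Phi:=r^{-1/2}(\phi,\omega^{-1}M_+\phi)$
solves~\eqref{sys} with $W_\pm:=V_\pm>0$.
Near the origin, $\Phi$ is $r^{\nu+2}$ times a smooth even function of~$r$,
since $V_+=(\nu+2)^2+O(r^2)$.
At infinity, $\xi/r$ and $V_+/r^2$ tend to~$1$ and their derivatives tend to~$0$.
Thus $\Phi$ is bounded if $\omega\leq1$. If $\omega>1$, then
$\phi\sim(1-\sqrt{1+\omega})^2\,\tilde v_2$ and $\Phi_2\sim-\Phi_1$.

\paragraph{\fbox{Case $\omega>1$.}}
For every~$\ell$ we have $\Phi_1\Phi_2<0$ on a maximal interval $(\tau_0,\infty)$.
One component~$\Phi_j$ vanishes at $\tau_0\geq-\infty$.
Multiplying its equation by~$\Phi_j$, we reach the contradiction
$$
 0\leq\int_{\tau_0}^\infty\big(\dot\Phi_j^2+W_\pm\Phi_j^2\big)\,d\tau
 =\omega\int_{\tau_0}^\infty r^2\,\Phi_1\Phi_2\,d\tau<0\,.
$$

\paragraph{\fbox{Case $\omega\leq1$, $\ell=0$.}}
By Lemma~\ref{Lem.V}, $\Phi\cdot\ddot\Phi\geq0$. So $|\Phi|^2$ is a bounded convex
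function on~$\Real$ which vanishes at~$-\infty$. This forces $\Phi=0$.

\paragraph{\fbox{Case $\omega\leq1$, $\ell\geq1$.}}
The quadratic form of~\eqref{sys} is
$$
 \mathfrak q[\Phi]=\mathfrak b_+[\Phi_1]+\mathfrak b_-[\Phi_2]
 +\int r^2\big(\Phi_1^2+\Phi_2^2-2\omega\Phi_1\Phi_2\big)\,d\tau\,,
$$
where $\mathfrak b_\pm$ is the form of $-\partial_\tau^2+W_\pm-r^2$ on $H^1(\Real)$.
The last integrand is non-negative. Our solution lies in the domain
of~$\mathfrak q$ and is $\mathfrak q$-orthogonal to all of it.
Recall that the negative eigenvalues of $-\partial_\tau^2-l(l+1)\cosh^{-2}\tau$
are $-(l-j)^2$, with integers $0\leq j<l$.
By~\eqref{dom}, $r^2U$ is dominated by a translate of such a potential with
$l<d/2=\nu+1$, and $p\,r^2U$ by one with $l<\nu+2$.
Consequently, $\mathfrak q$ is positive definite if $\ell\geq2$, a contradiction.

If $\ell=1$, then $\mathfrak q$ is positive definite on a subspace of codimension
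one. But $L_+\partial_jQ=0$ shows that $\Xi:=r^\nu Q'\,(1,\eta)$ has
$\mathfrak q[\Xi]<0$ for small $\eta>0$. So $\mathfrak q\leq0$ on the
two-dimensional span of $\Phi$ and~$\Xi$, again a contradiction.
\end{proof}

\section{Subordination: the method of multipliers}\label{Sec.mult}

We now show that an eigenfunction in~$\X_c$ is the only possible obstruction to
the existence of a corrector.

\begin{proof}[Proof of Theorem~\ref{Thm.sub}]
We identify bounded quadratic forms on~$\X_c$ with symmetric operators, and work
in the real Banach space of compact symmetric operators. It contains
$S_0:=(C_0+\frac12)\|\cdot\|^2_\loc$ and the linear space~$\mathcal D$ of all
forms~$\DK$. The set $\mathcal O:=\{S:\sup\sigma(S)<\frac12\}$ is open and convex.
If $S_0-\mathcal D$ meets~$\mathcal O$, then \eqref{sub} holds.

Suppose it does not. By the Hahn--Banach theorem, there is a symmetric
trace-class operator $\Sigma\neq0$ such that $\mathrm{tr}(\Sigma\,\cdot)$ is
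bounded above on~$\mathcal O$ and bounded below on $S_0-\mathcal D$.
The first property gives $\Sigma\geq0$, so $\Sigma=\sum_ke_k\otimes e_k$ with
$e_k\in\X_c$ and $\sum_k\|e_k\|_\X^2<\infty$. The second gives
\begin{equation}\label{stat}
 \sum_k\DK[e_k]=0\qquad\mbox{for every corrector }K\,.
\end{equation}

Regard the elements of~$\X$ as $\Real^2$-valued functions. Then $-i\Lin$ becomes
$\mathcal A:=\big(\begin{smallmatrix}0&L_-\\-L_+&0\end{smallmatrix}\big)$,
and its formal transpose~$\mathcal A^t$ preserves $C_0^\infty$.
For $\varphi\in C_0^\infty(\Real^d;\Com^2)$ define
$J\varphi:=(\int e_k\cdot\varphi)_k\in\ell^2$, and let $\mathcal H$ be the closure
of the range of~$J$. Identity~\eqref{stat} says that
$$
 (J\mathcal A^t\varphi,J\psi)_{\ell^2}=-(J\varphi,J\mathcal A^t\psi)_{\ell^2}\,.
$$
In particular, $J\varphi=0$ implies $J\mathcal A^t\varphi=0$. Hence
$\mathcal B\,J\varphi:=-iJ\mathcal A^t\varphi$ is a well-defined symmetric
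operator with dense domain in~$\mathcal H$.
The operator $\mathcal B\oplus(-\mathcal B)$ has equal deficiency indices, and so
has a self-adjoint extension. By the spectral theorem, there are a
$\sigma$-finite measure space~$\Omega$, a real function~$\omega$ on~$\Omega$ and
an isometry $\Pi:\mathcal H\to L^2(\Omega)$ such that
$$
 \Pi J\mathcal A^t\varphi=i\omega\,\Pi J\varphi\,.
$$

Extend $\Pi$ by zero to~$\ell^2$, with standard basis $(\delta_k)$.
The tensor $\sum_ke_k\otimes\delta_k$ belongs to $\X_c^{\Com}\otimes\ell^2$,
where $\X_c^\Com$ is the complexification. Its image under $1\otimes\Pi$ is a
function $\mathsf e\in L^2(\Omega;\X_c^\Com)$ with
$(\Pi J\varphi)(z)=\int\mathsf e(z)\cdot\varphi$.
Using a countable dense set of test functions, we conclude that
$$
 \mathcal A\,\mathsf e(z)=i\omega(z)\,\mathsf e(z)
$$
as distributions, for almost every $z\in\Omega$.

If $\omega(z)\neq0$, Proposition~\ref{Prop.evs} applied to
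$(\mathsf e_1,-i\mathsf e_2)$ gives $\mathsf e(z)=0$.
If $\omega(z)=0$, then $(1-\Delta)\mathsf e(z)\in L^2$, so $\mathsf e(z)\in H^2$.
Thus $\mathsf e_1$ is a combination of the $\partial_jQ$ and $\mathsf e_2$ is a
multiple of~$Q$. Orthogonality to $y_jQ$ and to~$\rho$ gives $\mathsf e(z)=0$ again.
Therefore $J=0$, which contradicts $\Sigma\neq0$.
\end{proof}

We also need a localised form of~\eqref{Weinstein}.

\begin{Lemma}\label{Lem.coer}
There are $r_*,c>0$ such that
$\|\nabla\eps\|^2+\int_{r\leq r_*}|\eps|^2-\int U(p\,\eps_1^2+\eps_2^2)
\geq c\,\|\eps\|_\X^2$ for all $\eps\in\X_c$.
\end{Lemma}
\begin{proof}
Otherwise there are unit vectors $\eps^{(k)}\in\X_c$ for which the left-hand side,
with $r_*=k$, is at most~$1/k$. Along a subsequence they converge weakly to some
$\eps\in H^1\cap\X_c$ with $(\Lin\eps,\eps)\leq0$. By~\eqref{Weinstein}, $\eps=0$.
Compactness gives $\|\eps^{(k)}\|_\loc\to0$, and then
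$\|\nabla\eps^{(k)}\|\to0$ as well. This contradicts the normalisation.
\end{proof}

\section{Self-similar profiles: the outgoing Green function}\label{Sec.prof}

We construct approximate zeros of
$$
 \mathcal R_b(w):=-\Delta w+w-ib\Lambda w-f(w)\,.
$$
They combine the localised profile and the radiation of \cite{MR2,MR3,MR4} in one
function. From now on, $A:=b^{-2}$, and $c,C$ denote positive constants depending
only on~$d$.

\begin{Lemma}\label{Lem.prof}
For small $|b|$ there are radial functions~$P_b$ and numbers~$\Gamma_b$, with
$P_0=Q$, $\Gamma_0=0$ and $|b|\log\Gamma_b\to-\pi$ as $b\to0$, such that the
following holds.
\begin{enumerate}
\item[\emph{(a)}]
For every~$k$, the map $b\mapsto(1+r^2)^kP_b$ is $C^1$ with values in
$W^{2,\infty}$. Moreover, $\partial_bP_b|_{b=0}=-\frac i4r^2Q$, and
$b^{-1}\partial_b\|P_b\|^2\to\frac12\|rQ\|^2$ as $b\to0$.
\item[\emph{(b)}]
For $b\neq0$, $\Psi:=\mathcal R_b(P_b)$ is the sum of Lipschitz functions $\Pin$
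and~$\Pout$, supported in $\{r\leq2A\}$ and $\{A\leq r\leq2A\}$ respectively, and
\begin{gather*}
 |\Pin|+|\Lambda\Pin|\leq e^{-c/|b|}\,\Gamma_b^{1/2}\,,\qquad
 (P_b,\Lambda\Pout)\geq c\,\Gamma_b\,,\\
 \|\Pout\|+\|\Lambda\Pout\|+\|P_b\|_{H^1(r\geq A/2)}\leq C\,\Gamma_b^{1/2}\,.
\end{gather*}
\item[\emph{(c)}]
One has $|\Lambda P_b|\leq C(1+r^2)|P_b|$ outside a set~$\Omega_b$ with
$\int_{\Omega_b}(|P_b|+|\Lambda P_b|)^{p+1}\leq|b|\,\Gamma_b$.
\end{enumerate}
\end{Lemma}
\begin{proof}
We treat $b>0$ and put $P_{-b}:=\overline{P_b}$, $\Gamma_{-b}:=\Gamma_b$.
With $\beta:=b^2/4$ and $V:=1-\beta r^2$,
$$
 \mathcal R_b(e^{-ibr^2/4}R)=e^{-ibr^2/4}\big(-\Delta R+VR-f(R)\big)\,.
$$
Let $\Theta(r):=\int_0^r\sqrt{\max\{V,0\}}$. Then $b\,\Theta(x/b)$ is independent
of~$b$, and $\Theta=\Theta_\infty:=\pi/(2b)$ for $r\geq2/b$.
Put $\bar p:=\min\{p,2\}$, and fix $0<x_1<x_2<2$ with $x_1$ so close to~$2$ that
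$\Theta_1:=\Theta(x_1/b)$ satisfies
\begin{equation}\label{x1}
 (\bar p+1)\,\Theta_1>2\,\Theta_\infty\,,\qquad\mbox{and hence}\qquad
 \bar p\,\Theta_1>\Theta_\infty\,.
\end{equation}
We write $g\lessapprox h$ if $|g|\leq e^{o(1)/b}\,h$ as $b\to0$, uniformly on the
range of~$r$ in question.

\paragraph{The core.}
Choose a smooth $v:[0,\infty)\to[v_0,1]$, with $v_0>0$, which equals $1-z$ for
$z\leq x_2^2/4$ and is constant for large~$z$. Let $Y_\mu$ be the space of real
continuous radial functions with finite norm $\|e^{\mu r}\cdot\|_\infty$, and fix
$0<\mu<\sqrt{v_0}/p$. The kernel of $G_\beta:=(-\Delta+v(\beta r^2))^{-1}$ is
positive and pointwise dominated by that of $(-\Delta+v_0)^{-1}$. So $G_\beta$ is
uniformly bounded on $Y_{\mu'}$ for $0\leq\mu'\leq p\mu$. By the resolvent
identity, it is a $C^1$ function of $\beta\geq0$ as an operator from $Y_{p\mu}$
to~$Y_\mu$.

The map $R\mapsto R-G_\beta(\max\{R,0\})^p$ on~$Y_\mu$ is therefore $C^1$ in
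$(\beta,R)$. Its derivative in~$R$ at $(0,Q)$ is $1-pG_0U$, an injective compact
perturbation of the identity. The implicit function theorem provides a $C^1$
curve of positive solutions $R=R_\beta$ of
$$
 -\Delta R+v(\beta r^2)R=R^p\,,\qquad R_0=Q\,,\qquad
 \partial_\beta R|_{\beta=0}=\rho\,.
$$
By the equation and radial symmetry, the curve is $C^1$ in $W^{2,\infty}$ with the
weight~$e^{\mu r/2}$. Harnack's inequality gives $|R'|\leq CR$.
For each $\eta\in(0,1)$, the function $\exp(-(1-\eta)\int_0^r\sqrt{v})$ is a
supersolution of $-\Delta+v-R^{p-1}$ for $r\geq r_\eta$ and small~$b$.
By the maximum principle,
$$
 R+|R'|\lessapprox e^{-\Theta}\qquad\mbox{for }r\leq x_2/b\,.
$$

\paragraph{The Green function.}
Let $S$ be a radial solution of $\Delta S=VS$, and $k:=\max\{|V|,b\}^{1/2}$.
The logarithmic derivative of $|S'|^2+k^2|S|^2$ is bounded in modulus by
$(V+k^2)/k+2(d-1)/r+2|k'|/k$. The first term equals~$2\Theta'$, except on an
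interval of length $O(1)$ where it is bounded. Hence
\begin{equation}\label{prop}
 |(S,S')(r)|\leq b^{-C}e^{|\Theta(r)-\Theta(r')|}\,|(S,S')(r')|\,,\qquad
 1\leq r,r'\leq2A\,.
\end{equation}
Let $S_0$ be the regular solution with $S_0(0)=1$. Let $S_+$ be the solution with
$S_+(A)=1$ and $S_+'(A)=ik(A)$.

On $(0,2/b)$, the function $z:=S_0'/S_0$ is positive and solves
$z'=V-z^2-(d-1)z/r$. At a point where $z=\sqrt V-d/r$, this equation gives
$z'\geq d^2/r^2>(\sqrt V-d/r)'$. Hence $z>\sqrt V-d/r$ throughout, and
$S_0(2/b)\geq c\,b^de^{\Theta_\infty}$.
Since $S_0$ is real, evaluating the Wronskian
$\mathsf w:=r^{d-1}(S_0'S_+-S_0S_+')$ at $r=A$ and using~\eqref{prop} gives
$b^Ce^{\Theta_\infty}\leq|\mathsf w|\leq b^{-C}e^{\Theta_\infty}$.
Also $S_0,S_0'\lessapprox e^{\Theta}$ and, for $r\geq1$,
$S_+,S_+'\lessapprox e^{\Theta_\infty-\Theta}$.
By Duhamel's formula and~\eqref{prop}, the derivatives of these functions in~$b$
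obey the same bounds. Consequently, the Green function
$$
 \mathcal G(r,r'):=\mathsf w^{-1}S_0(\min\{r,r'\})\,S_+(\max\{r,r'\})
$$
of $-\Delta+V$ satisfies
\begin{equation}\label{Green}
 \mathcal G,\ \partial_r\mathcal G,\ \partial_b\mathcal G,\ \partial_b\partial_r\mathcal G
 \ \lessapprox\ e^{-|\Theta(r)-\Theta(r')|}\,,\qquad r\leq2A\,,\quad1\leq r'\leq2A\,.
\end{equation}

On $[A/2,2A]$ we have $k=\frac{br}2-\frac1{br}+O(b^3)$. There the functions
$r^{(d-1)/2}S_+$ and $Y_\pm:=k^{-1/2}e^{\pm i\int k}$ all solve equations of the
form $Y''=(-k^2+O(r^{-2}))Y$. Write the first as $a_+Y_++a_-Y_-$ by variation of
constants. Then $a_-/a_+=O(b^3)$ at $r=A$, and
$|a_\pm'|\leq Cb^5(|a_+|+|a_-|)$. It follows that
\begin{equation}\label{WKB}
 c\leq|S_+|\leq C\,,\qquad S_+'/S_+=ik+O(b^2)\qquad\mbox{on }[A/2,2A]\,.
\end{equation}

\paragraph{The tail.}
Let $\chi_1$ be a smooth cut-off in the variable~$br$, equal to~$1$ for
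$br\leq x_1$ and to~$0$ for $br\geq x_2$. Let $\chi$ be a smooth non-increasing
cut-off in the variable~$r/A$, equal to~$1$ for $r\leq A$ and to~$0$ for
$r\geq2A$. Define
\begin{gather*}
 \mathcal F:=2\chi_1'R'+R\,\Delta\chi_1\,,\qquad
 W(r):=\int\mathcal G(r,r')\,\mathcal F(r')\,r'^{\,d-1}dr'\,,\\
 P_b:=e^{-ibr^2/4}(\chi_1R+\chi W)\,,\qquad \Gamma_b:=A^d\,|W(A)|^2\,.
\end{gather*}
Then $(-\Delta+V)(\chi_1R+W)=\chi_1R^p$. By~\eqref{Green},
\begin{equation}\label{W}
 W,W'\lessapprox e^{-\Theta_1}\quad\mbox{for }r\leq2A\,,\qquad
 W,W'\lessapprox e^{\Theta-2\Theta_1}\quad\mbox{for }r\leq x_1/b\,.
\end{equation}
For $r\geq x_2/b$, Green's formula gives
$W=\mathsf w^{-1}S_+\int S_0\,\chi_1R^p\,r^{d-1}dr$.
The integral is at least~$c$ and is $\lessapprox1$. Hence $b\log\Gamma_b\to-\pi$.

Both $\mathcal F$ and $\partial_b\mathcal F$ are $O(e^{-c/b})$.
By~\eqref{Green} and the equation for~$W$, the difference $P_b-e^{-ibr^2/4}R$ and
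its derivative in~$b$ are exponentially small in each norm occurring in~(a).
Together with $(Q,\rho)=\frac12\|rQ\|^2$, this proves~(a).

The pointwise bound in~(c) holds where $r\leq x_1/b$ and $R\geq2(|W|+|W'|)$.
On the rest of the support, $|P_b|+|\Lambda P_b|\lessapprox e^{-\Theta_1}$.
So (c) follows from~\eqref{x1}.

For~(b), put $\zeta:=e^{-ibr^2/4}W$ and
$$
 \Pin:=e^{-ibr^2/4}\chi_1R^p-f(P_b)\,,\qquad
 \Pout:=-\zeta\,\Delta\chi-2\chi'\zeta'-ibr\chi'\zeta\,.
$$
For $r\leq x_1/b$, the function $f(R+W)-f(R)$ and its derivative are bounded by
$C(R+|W|)^{p-1}(|W|+|W'|)$, because $|R'|\leq CR$.
For $r\geq x_1/b$ we estimate the two terms of~$\Pin$ separately.
In both regions \eqref{W} gives $\Pin,\Lambda\Pin\lessapprox e^{-\bar p\,\Theta_1}$,
which suffices by~\eqref{x1}.

On $[A/2,2A]$, \eqref{WKB} shows that $|\zeta|^2$ is comparable to
$A^{-d}\Gamma_b$ and that $r\zeta'=(-i/b+O(1))\zeta$. The equation for~$\zeta$
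then gives $|\zeta''|\leq C|\zeta|$. This proves the $L^2$ bounds. Moreover,
$\Pout=(-ibr\chi'+O(b^3))\zeta$ and $\Lambda P_b=(-i\chi/b+O(1))\zeta$ there, so
$$
 (P_b,\Lambda\Pout)=-(\Lambda P_b,\Pout)
 =-\int r\chi\chi'\,|\zeta|^2+O(b\,\Gamma_b)\geq c\,\Gamma_b\,.\qedhere
$$
\end{proof}

\section{The blow-up rate: the corrected virial identity}\label{Sec.dyn}

We abbreviate $P:=P_b$ and $\Gamma:=\Gamma_b$. At $b=0$ we have $\Psi=0$, and
expressions such as $b^{-6}\Gamma$ are read as zero. With $f'$ the real
differential of~$f$, put
$$
 N:=f(P+\eps)-f(P)-f'(P)\eps\,,\qquad
 G:=F(P+\eps)-F(P)-\Re\big(f(P)\overline\eps\big)\,.
$$
By homogeneity, $|G|\leq C(|P|^{p-1}|\eps|^2+|\eps|^{p+1})$ and
$|N|\leq C(|P|^p+|\eps|^p)$. Likewise $|P||N|\leq C|P|^{p-1}|\eps|^2$ if
$p\leq2$, with the additional term $C|P||\eps|^p$ if $p>2$.
Lemma~\ref{Lem.prof}(a),(c) and the Gagliardo--Nirenberg inequality
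$\int|\eps|^{p+1}\leq C\|\eps\|^{4/d}\|\nabla\eps\|^2$ therefore give
\begin{equation}\label{nonlin}
 \int\Big(2|G|+|N|\,|\Lambda P|+|N|\,r^2|P|\Big)
 \leq C_1\Big(\|\eps\|_\loc^2+\|\eps\|^{4/d}\|\nabla\eps\|^2+|b|\,\Gamma\Big)\,,
\end{equation}
where $C_1$ depends only on~$d$. We fix the corrector~$K$ of
Theorem~\ref{Thm.sub} with $C_0:=C_1+\frac12$, and only then choose $\alpha$ small.

Let $u$ be as in Theorem~\ref{Thm.main}. A Galilean transformation makes the
momentum zero. It preserves the mass, does not increase the energy, and changes
$\|\nabla u(t)\|^2$ by a constant. So we assume zero momentum, and write
$E_0:=E(u_0)<0$. By~\eqref{close} and the implicit function theorem, there are
$C^1$ functions $\lambda>0$, $x$, $\gamma$, $b$ on $[0,T)$ such that
$$
 w(t,y):=e^{-i\gamma}\lambda^{d/2}u(t,\lambda y+x)=P_b(y)+\eps(t,y)
$$
and
\begin{equation}\label{orth}
 (\eps,r^2P)=(\eps,y_jQ)=(\eps,i\rho)=0\,,\qquad(\eps,i\Lambda P)+K[\eps]=0\,.
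\end{equation}
Indeed, the quadratic term~$K$ does not contribute to the Jacobian at~$Q$.
The Jacobian pairs $\Lambda Q$, $\partial_jQ$, $iQ$, $ir^2Q$ with
$r^2Q$, $y_jQ$, $i\rho$, $i\Lambda Q$, and is triangular with non-zero diagonal.

Until the last step of the proof, $o(1)$ denotes a quantity which tends to zero
with~$\alpha$, uniformly in~$u$ and~$t$. Thus $\|\eps\|_{H^1}+|b|=o(1)$. Since
$\lambda^2E_0=E(w)$ and $E(Q)=0$, the quantities
$$
 \En:=\|\eps\|_\X^2+\lambda^2|E_0|>0\,,\qquad\sigma:=(\En+\Gamma)^{1/2}
$$
are $o(1)$ too. In the time $s:=\int_0^t\lambda^{-2}$, equation~\eqref{NLS} reads
\begin{equation}\label{weq}
 w_s=-i\big(\Psi+\Lin_b\eps-N\big)+m_1\Lambda w+m_2\,iw+m_3\cdot\nabla w\,.
\end{equation}
Here $\Lin_b:=-\Delta+1-ib\Lambda-f'(P)$ is symmetric, and
$$
 m=(m_1,m_2,m_3,m_4):=(\lambda_s/\lambda+b,\ 1-\gamma_s,\ x_s/\lambda,\ b_s)\,.
$$
Finally, let $g(b):=\frac12(P,i\Lambda P)$. By Lemma~\ref{Lem.prof}(a), $g$ is
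$C^1$ and $g'(0)=\frac14\|rQ\|^2>0$.

\begin{Lemma}\label{Lem.vir}
If $\alpha$ is small enough, then
\begin{gather}
 |m|=o(\sigma)\,,\qquad|m_1|\leq C\En+\Gamma^{1/2}\,,\label{mod}\\
 g(b)_s\geq\tfrac18\,\En-Cb^{-6}\Gamma\,,\label{vir1}\\
 g(b)_s\geq c\,(\En+\Gamma)-C\int_{A\leq r\leq2A}|w|^2\qquad(b\neq0)\,.\label{vir2}
\end{gather}
\end{Lemma}
\begin{proof}
With $E'(P):=-\Delta P-f(P)$, direct calculation gives
\begin{equation}\label{alg}
\begin{gathered}
 (\Psi,\Lambda P)=2E(P)\,,\qquad\Lin_b\Lambda P=\Lambda\Psi+2E'(P)\,,\\
 \Lin_b(ir^2P)=ir^2\Psi-4i\Lambda P+2br^2P\,.
\end{gathered}
\end{equation}
By Lemma~\ref{Lem.prof}(b), $(\Psi,\varphi)=o(\Gamma^{1/2})$ whenever
$\|(1+r)\varphi\|\leq C$. In particular, $E(P)=o(\Gamma^{1/2})$.
Conservation of energy and momentum reads
\begin{equation}\label{cons}
\begin{gathered}
 2\lambda^2E_0=2E(P)+2(E'(P),\eps)+\|\nabla\eps\|^2-2\int G\,,\\
 0=2(\eps,i\nabla P)+(\eps,i\nabla\eps)\,.
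\end{gathered}
\end{equation}
Since $E'(Q)=-Q$ and $\|\eps\|=o(1)$, these identities and~\eqref{orth} show that
\begin{equation}\label{almost}
 (\eps,\varphi)=o(\sigma)\quad\mbox{for each }\varphi\in\mathcal N\,,
 \qquad\mbox{and so}\qquad\mathrm{dist}_\X(\eps,\X_c)=o(\sigma)\,.
\end{equation}

We test~\eqref{weq} with three kinds of multipliers.
First, let $\varphi$ be a fixed Schwartz function. Since
$|N|\leq\eta|\eps|+C_\eta|\eps|^{p+1}$ for every $\eta>0$,
\begin{equation}\label{test}
 (\eps,\varphi)_s=(\eps,\Lin(i\varphi))
 +\big(m_1\Lambda Q+m_2\,iQ+m_3\cdot\nabla Q+\tfrac i4b_s\,r^2Q,\ \varphi\big)
 +o(\sigma+|m|)\,.
\end{equation}
The choices $\varphi=i\rho$ and $\varphi=y_jQ$, together with~\eqref{almost}, yield
\begin{equation}\label{m23}
 |m_2|+|m_3|\leq C|b_s|+o(\sigma+|m|)\,.
\end{equation}
The choices $\varphi=\varphi_j,\psi_j$ yield
$K[\eps]_s=\DK[\eps]+O(\sigma|m|)+o(\sigma^2)$.

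The second multiplier is $i\Lambda P$. By~\eqref{orth},
$2g(b)=(w,i\Lambda P)+K[\eps]$. Hence
$$
 g(b)_s=(w_s,i\Lambda P)+b_s\,(\eps,i\Lambda\partial_bP)+K[\eps]_s\,.
$$
The functions $\Lambda P$, $iP$ and $\nabla P$ are orthogonal to $i\Lambda P$.
Inserting \eqref{weq}, \eqref{alg} and~\eqref{cons}, we obtain the corrected
virial identity
\begin{multline}\label{virial}
 g(b)_s=2\lambda^2|E_0|+\|\nabla\eps\|^2+\DK[\eps]-2\int G+(N,\Lambda P)\\
 -(\eps,\Lambda\Pout)+O(\sigma|m|)+o(\sigma^2)\,,
\end{multline}
where $(\eps,\Lambda\Pin)$ has been included in the last term. Since
\begin{equation}\label{out}
 |(\eps,\Lambda\Pout)|\leq C|b|^{-3}\,\Gamma^{1/2}\|\eps\|_\loc\,,
\end{equation}
it follows from~\eqref{nonlin} that
\begin{equation}\label{bs}
 |b_s|\leq C\big(\En+b^{-6}\Gamma+\sigma|m|\big)\,.
\end{equation}

The third multiplier is $r^2P$. Differentiating $(\eps,r^2P)=0$ gives
$$
 m_1\|rP\|^2=(\Psi-N,ir^2P)+(\eps,\Lin_b(ir^2P))+O(\sigma|m|+|b_s|)\,.
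$$
By \eqref{alg} and~\eqref{orth}, the middle term equals $(\eps,ir^2\Psi)+4K[\eps]$.
With~\eqref{nonlin} we get
\begin{equation}\label{m1}
 |m_1|\leq C\big(\En+\sigma|m|+|b_s|\big)+o(\Gamma^{1/2})\,.
\end{equation}
Now \eqref{m23}, \eqref{bs} and~\eqref{m1} imply~\eqref{mod}.

It remains to use subordination. By~\eqref{sub}, the bounded form
$\|\nabla\eps\|^2+\DK[\eps]-C_1\|\eps\|_\loc^2$ is at least $\frac12\|\eps\|_\X^2$
on~$\X_c$. In view of \eqref{nonlin}, \eqref{almost} and~\eqref{mod},
identity~\eqref{virial} gives
$$
 g(b)_s\geq\tfrac14\,\En-(\eps,\Lambda\Pout)-o(\Gamma)\,.
$$
Combined with~\eqref{out}, this yields~\eqref{vir1}. For~\eqref{vir2}, write
$\eps=w-P$ and use Lemma~\ref{Lem.prof}(b):
$$
 -(\eps,\Lambda\Pout)\geq c\,\Gamma-C\,\Gamma^{1/2}\|w\|_{L^2(A\leq r\leq2A)}\,.\qedhere
$$
\end{proof}

The negative term in~\eqref{vir2} is compensated by the mass which leaves the
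ball of radius~$A$. Let $\phi$ be a smooth non-increasing function, equal to~$1$
on $[0,\frac12]$ and to~$0$ on $[3,\infty)$, with $\phi'<0$ on $[1,2]$.
Put $\phi_A:=\phi(r/A)$ and, for $b>0$ and a constant $\kappa\in(0,1]$,
$$
 h(b):=\|P\|^2-\|Q\|^2-\kappa\int_0^bz\,g'(z)\,dz\,,\qquad
 \mathcal J:=h(b)+\int\phi_A|w|^2-\|P\|^2\,.
$$
By Lemma~\ref{Lem.prof}(a), $h'(b)/b$ has a positive limit as $b\to0$, which we
call~$2c_*$.

\begin{Lemma}\label{Lem.J}
There is $\kappa$ such that, for small~$\alpha$ and at all times when $b>0$ and
$\En\leq b^{10}$,
\begin{gather}
 \mathcal J_s\leq-c\,b\,\Gamma\,,\label{J1}\\
 c\,\En-C\Gamma^{1/2}\leq\mathcal J-h(b)\leq Cb^{-6}\En+C\Gamma^{1/2}\,.\label{J2}
\end{gather}
\end{Lemma}
\begin{proof}
By~\eqref{mod}, $|m|\leq b^5$, and so $|A_s/A|\leq2b^4$.
Put $\varpi:=-r\partial_r\phi_A\geq0$; then $|\nabla\phi_A|\leq2\varpi/A$.
Testing~\eqref{weq} with~$\phi_Aw$ gives
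\begin{align*}
 \frac d{ds}\int\phi_A|w|^2
 &\leq-(b-Cb^4)\int\varpi|w|^2+\frac4A\int\varpi\,|w|\,|\nabla w|\\
 &\leq-\frac b2\int\varpi|w|^2+Cb^3(\En+\Gamma)\,.
\end{align*}
In the last step we used $\int_{r\geq A/2}|\nabla w|^2\leq C(\En+\Gamma)$.
Since $\varpi\geq c$ on $[A,2A]$, subtracting $\kappa b$ times~\eqref{vir2}
proves~\eqref{J1} for small~$\kappa$.

Next, Lemma~\ref{Lem.prof}(b) gives
$\mathcal J-h(b)=2(P,\eps)+\int\phi_A|\eps|^2+O(\Gamma^{1/2})$.
We compute $(P,\eps)$ from~\eqref{cons}, using $E'(P)=\Psi-P+ib\Lambda P$ and
$b\,(\eps,i\Lambda P)=-bK[\eps]=o(\En)$. For every $\eta>0$,
$$
 \big|2G-\Re\big(\overline\eps\,f'(P)\eps\big)\big|
 \leq\eta\,|P|^{p-1}|\eps|^2+C_\eta|\eps|^{p+1}\,,
$$
and $(1+r)^3|f'(P)-f'(Q)|=o(1)$ uniformly. Therefore
$$
 \mathcal J-h(b)=2\lambda^2|E_0|+\|\nabla\eps\|^2+\int\phi_A|\eps|^2
 -\int U(p\,\eps_1^2+\eps_2^2)+o(\En)+O(\Gamma^{1/2})\,.
$$
The lower bound in~\eqref{J2} follows from Lemma~\ref{Lem.coer} and~\eqref{almost}.
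The upper bound follows from $\int\phi_A|\eps|^2\leq CA^3\|\eps\|_\loc^2$.
\end{proof}

The last two lemmas reduce the main theorem to differential inequalities.

\begin{proof}[Proof of Theorem~\ref{Thm.main}]
The variable~$s$ ranges over all of $[0,\infty)$. If $T=\infty$, this is because
$\lambda^2|E_0|\leq1$. If $T<\infty$, it is because $\lambda\to0$ while
$|\lambda_s/\lambda|\leq1$.

\paragraph{The sign of $b$.}
Suppose that $b\leq0$ for all~$s$. By \eqref{mod} and~\eqref{vir1}, for a
suitable constant~$C'$,
$$
 \big(\log\lambda+C'g(b)\big)_s
 \geq\En+|b|-\Gamma^{1/2}-Cb^{-6}\Gamma\geq\lambda^2|E_0|\,.
$$
As $g(b)$ is bounded, $\lambda$ is bounded away from zero, and the same inequality
then gives $\lambda\to\infty$. This contradicts $\lambda^2|E_0|\leq1$.
So $b(s_0)>0$ for some~$s_0$. By~\eqref{vir1}, $b_s>0$ whenever $b=0$.
Hence $b>0$ on $[s_0,\infty)$.

\paragraph{The size of $\En$.}
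By~\eqref{vir1}, $b_s\geq c\,b^{20}$ whenever $\En\geq b^{20}$. Since $b$ is
bounded, there is $s_1\geq s_0$ at which $\En<b^{20}$.
We claim that $\En<b^{10}$ on $[s_1,\infty)$.
Otherwise there is an interval $[s_2,s_3]$ on which $b^{20}\leq\En\leq b^{10}$,
with $\En=b^{20}$ at~$s_2$ and $\En=b^{10}$ at~$s_3$.
On this interval $b$ and $h(b)$ increase, while $\mathcal J$ decreases
by~\eqref{J1}. Since $\Gamma^{1/2}\leq b^{14}$, \eqref{J2} gives
$c\,b(s_3)^{10}\leq C\,b(s_3)^{14}$. This is false for small~$\alpha$.

\paragraph{Integration.}
From here on, limits refer to $s\to\infty$.
On $[s_1,\infty)$ we have~\eqref{J1} and $\mathcal J=h(b)+O(b^4)$, so
$\mathcal J$ is decreasing and comparable to~$b^2$. By~\eqref{J1} its limit
cannot be positive. Hence $b\to0$, and
$\tilde b:=(\mathcal J/c_*)^{1/2}$ satisfies $\tilde b/b\to1$.
Let $\eta\in(0,1)$. For large~$s$, \eqref{J1} and~\eqref{vir1} yield
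$$
 \tilde b_s\leq-e^{-(\pi+\eta)/\tilde b}\,,\qquad b_s\geq-e^{-(\pi-\eta)/b}\,.
$$
Thus $(e^{(\pi+\eta)/\tilde b})_s\geq1$ and $(e^{(\pi-2\eta)/b})_s\leq1$ for
large~$s$. Since $\eta$ is arbitrary, $b\log s\to\pi$. By~\eqref{mod},
$$
 \frac{\lambda_s}\lambda\sim-\frac\pi{\log s}\,,\qquad
 \log\lambda\sim-\frac{\pi s}{\log s}\,,\qquad
 (\lambda^2\log s)_s\sim-2\pi\lambda^2\,.
$$
Therefore $T=\int_0^\infty\lambda^2\,ds$ is finite, and
$\lambda^2\log s\sim2\pi(T-t)$. Taking logarithms twice gives
$\log|\log(T-t)|\sim\log s$. Finally,
$\lambda\|\nabla u\|=\|\nabla w\|\to\|\nabla Q\|$, because $b$ and~$\En$ tend to
zero. This proves~\eqref{loglog}.
\end{proof}

\end{document}
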